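\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Oh}{\mathcal O}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Equations are stable]{Equations over free monoids and hyperbolic groups are stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite system of equations without constants, over a free monoid, a free group or a hyperbolic group, is stable: an assignment which satisfies the equations up to a small proportion of errors becomes an exact solution after a small proportion of its letters is edited. Errors are measured by edit distance in monoids and by the bi-invariant word metric in groups.

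For long assignments the exact solution can be drawn from finitely many families, each obtained by substitution into one fixed solution over a free monoid or free group. Thus solution sets, which by Hmelevskii's theorem need not have a finite parametrization, have one up to any prescribed relative error. The bounds are effective and independent of the number of generators.
\end{abstract}

\maketitle

\subsection*{Introduction}
This paper proves that words which almost satisfy a system of equations are close to words which satisfy it exactly. Fix a system without constants and a number $\eps>0$. We compute $\delta>0$ and a finite list of solutions with the following property. If words of total length $N$ satisfy the system up to $\delta N$ insertions and deletions, then $\eps N$ insertions and deletions turn them into a homomorphic image of a solution on the list. The same holds in free groups and, for large $N$, in every group with a hyperbolic Cayley graph. The list then consists of solutions over a free group, whatever the ambient group is.

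The proof rests on a dichotomy which holds at a well chosen scale. Almost every factor of an approximate solution is either a free parameter, or part of a long stretch that is close in edit distance to a power of one word. We replace these stretches by exact powers and find consistent exponents by solving a linear system of bounded size.

Exact descriptions of solution sets are necessarily more complicated. Hmelevskii \cite{Hm} showed that the solutions of $XYZ=ZTX$ cannot be given by finitely many expressions with word parameters and integer exponents. Razborov \cite{Raz} described the solutions over a free group by a diagram which involves infinite groups of automorphisms, and Sela \cite{Sela} treated torsion-free hyperbolic groups. Ciobanu, Diekert and Elder \cite{CDE} proved that solution sets over free monoids and free groups are EDT0L languages, and Ciobanu and Elder \cite{CE} extended this to hyperbolic groups. All these descriptions iterate morphisms without bound. Our theorem says that, in the absence of constants, the iteration can be dispensed with at the price of an arbitrarily small relative error.

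The question whether approximate solutions lie near exact ones goes back to Ulam. For permutations the answer is positive for $XY=YX$ \cite{AP} and negative for many other systems \cite{BLT}. For words, the closest work we know concerns approximate periodicity in pattern matching \cite{CKW}; we know of no earlier result for general systems. The metric we use on groups is studied in \cite{BGKM}.

Several ideas in the proof come from elsewhere. The dichotomy is a finite analogue of the fact that interval exchanges and other systems of finite rank are loosely Bernoulli \cite{KS,ORW}. The scale is chosen by an energy increment, as in the regularity lemma for words \cite{APP}, and factors are clustered using a random radius, as in \cite{CKR}. Families of parallel intervals are standard in the Rips machine \cite{GLP}, and linear equations for exponents are standard in bounds on periodicity \cite{KP}. The group case uses shortest systems of cuts, as in \cite{Ol}, and the level argument of \cite{LT}.

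The paper does not settle the main open problem on word equations, which asks whether satisfiability is in $\mathsf{NP}$; see \cite{Yon} for its present state. Nor do we claim that our dependence of $\delta$ on $\eps$ is optimal. Constants can be handled only by allowing them to be perturbed as well, and Section~\ref{sec:ex} shows that this is unavoidable.

\subsection*{Article organisation}
Section~\ref{sec:pre} fixes notation. Section~\ref{sec:main} states Theorem~\ref{thm:main} and derives its corollaries. Section~\ref{sec:mon} contains the central construction and proves the monoid case. Section~\ref{sec:grp} reduces the group case to the same construction. The last section gives examples which mark the limits of the theorem.

\section{Preliminaries}\label{sec:pre}

\subsection{Monoids, groups and their metrics}
Throughout, $M$ is one of the following, where the set $S$ may be infinite.
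\begin{itemize}
\item In the \emph{monoid case}, $M=S^*$, and $d(g,h)$ is the least number of insertions and deletions of letters which transform $g$ into $h$.
\item In the \emph{group case}, $M$ is a group with a symmetric generating set $S$ whose Cayley graph is $\kappa$-hyperbolic. The \emph{norm} $\|g\|$ is the least number of conjugates of elements of $S$ whose product is $g$, and $d(g,h)=\|g^{-1}h\|$.
\end{itemize}
The second metric also counts insertions and deletions, if one may pass freely between words representing the same element. We write $|g|$ for the word length of $g$. In both cases
\begin{equation}\label{eq:metric}
d(gg',hh')\le d(g,h)+d(g',h'),\qquad d(g,1)\le |g|.
\end{equation}
In the group case $d$ is invariant under inversion and under multiplication on either side.

For a word $p$ over $S$ we write $|p|$ for its number of letters and $p[i,j]$ for the factor between positions $i$ and $j$. In the group case $\ov p$ is the formal inverse of $p$. The distance between two words is the distance between their values in $M$. It is convenient to allow a \emph{blank} letter with value $1$.

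\begin{definition}
Two words $p,q$ are \emph{$t$-aligned} if their lengths differ by at most $t$, and $d(p[i,j],q[i,j])\le t$ whenever $0\le i\le j\le\min(|p|,|q|)$.
\end{definition}

\subsection{Equations and patterns}
A \emph{system} $\cS$ is a finite set of equations $U=V$, where $U$ and $V$ are words in finitely many variables and, in the group case, their inverses. There are no constants unless we say so. An \emph{assignment} $\sigma$ maps the variables to $M$. Its size, its defect and its distance to another assignment $\tau$ are
\[
|\sigma|=\sum_X|\sigma(X)|,\qquad
\df(\sigma)=\sum_{(U=V)\in\cS}d(\sigma(U),\sigma(V)),\qquad
d(\sigma,\tau)=\sum_X d(\sigma(X),\tau(X)).
\]
A \emph{solution} is an assignment of defect zero.

\begin{definition}
A \emph{pattern} for $\cS$ is a solution $h$ over some free monoid in the monoid case, and over some free group in the group case. An \emph{instance} of $h$ is an assignment $\alpha h$, where $\alpha$ is any homomorphism from that free monoid or free group to $M$.
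\end{definition}

Every instance of a pattern is a solution. Up to renaming letters there are finitely many patterns of size at most $B$, and they can be listed.

\subsection{Linear equations}
\begin{lemma}\label{lem:lin}
Given an integer matrix $A$, one can compute $H\ge1$ with the following property. If $v$ is a real vector with $\|Av\|_\infty\le t$, then there is an integer vector $k$ with $Ak=0$ and $\|k-v\|_\infty\le H(t+1)$.
\end{lemma}
\begin{proof}
Choose a rational matrix $A'$ with $AA'A=A$. Then $v-A'Av$ lies in the kernel of $A$. Round its coordinates with respect to a basis of the kernel consisting of integer vectors.
\end{proof}

\section{Stability of equations over free monoids and hyperbolic groups: the main results}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\cS$ be a system. There is a constant $C$, computable from $\cS$ in the monoid case and from $\cS$ and $\kappa$ in the group case, with the following property. Let $0<\eps<1$, and put
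\[
B=\exp(C\eps^{-20}),\qquad
\delta=\begin{cases}1/B&\text{in the monoid case,}\\ \exp(-B)&\text{in the group case.}\end{cases}
\]
For every assignment $\sigma$ with $\df(\sigma)\le\delta|\sigma|$ there is a solution $\tau$ with
\[
d(\sigma,\tau)\le\eps|\sigma|.
\]
If $|\sigma|\ge B$, or if $M$ is a free monoid or a free group with its standard generators, then $\tau$ can be chosen to be an instance of a pattern of size at most $B$.
\end{theorem}

The second assertion has content even when $\sigma$ is a solution.

\begin{corollary}
Consider a system over a free monoid or a free group, and let $\eps>0$ be rational. One can compute finitely many patterns such that every solution $\sigma$ is within $\eps|\sigma|$ of an instance of one of them. For a system with constants the same holds for all sufficiently long solutions, using patterns for the system obtained by erasing the constants.
\end{corollary}
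\begin{proof}
List the patterns of size at most $B$. After the constants are erased, every solution of the original system has bounded defect.
\end{proof}

Theorems about exact solutions now transfer to approximate ones. For example, the solutions in a free group of $XY=YX$, and of $X^pY^q=Z^r$ with $p,q,r\ge2$, generate cyclic groups \cite{LS}.

\begin{corollary}
In the group case the following hold.
\begin{enumerate}
\item Suppose that every solution of $\cS$ over a free group generates a cyclic group. If $|\sigma|\ge B$ and $\df(\sigma)\le\delta|\sigma|$, then $\sigma$ is within $\eps|\sigma|$ of a solution whose values are powers of one element.
\item Suppose that the group presented by $\cS$ has finite abelianization. Then every solution $\sigma$ of size $N\ge2$ satisfies
\[\sum_X\|\sigma(X)\|=\Oh\bigl(N/(\log N)^{1/20}\bigr).\]
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) every pattern is cyclic. In (2) every pattern is trivial, and for large $N$ we take $\eps=(C/\log N)^{1/20}$.
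\end{proof}

Finally, long coefficients can be regarded as variables with prescribed values.

\begin{corollary}
Fix a system over a free monoid, some of its variables $Y_1,\dots,Y_s$, and a rational $0<\eps<1$. Given an integer $N$ and words $c_1,\dots,c_s$ of total length at most $N$, an algorithm does one of the following in $\Oh(N^2)$ steps.
\begin{enumerate}
\item It reports correctly that no solution $\sigma$ of size at most $N$ has $\sigma(Y_i)=c_i$ for all $i$.
\item It outputs a solution $\tau$ with $\sum_i d(c_i,\tau(Y_i))\le\eps N$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps'=\eps/6$. If a solution as in (1) exists, then there are a pattern $h$ of size at most $B$ and a homomorphism $\alpha$ with $\sum_i d(c_i,\alpha h(Y_i))\le\eps'N$. When $h(Y_i)$ is nonempty, an optimal sequence of edits cuts $c_i$ into factors, one for each position of $h(Y_i)$. Round the interior cuts down to multiples of $\max(1,\lfloor\eps'N/B\rfloor)$. The total cost of the edits is now at most $3\eps'N$.

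For each letter $z$, replace $\alpha(z)$ by the nearest of the factors belonging to $z$, or by the empty word if there is none. This at most doubles the cost. The number of choices for $h$, for the rounded cuts and for the selected factors is bounded independently of $N$. The algorithm tries all of them and computes the edit distances by dynamic programming.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} in the monoid case}\label{sec:mon}

We prove a statement which serves for both cases. Let $\cW$ be a finite system of word equations without constants. In the group case the equations may contain formal inverses $\ov X$, and we solve them over a free monoid with an involution that fixes no letter. The only properties of $M$ used below are \eqref{eq:metric} and, in the group case, the invariance of $d$.

\begin{proposition}\label{prop:core}
One can compute from $\cW$ a constant $C_0$ with the following property. Let $0<\eps<1$, let $B_0=\exp(C_0\eps^{-20})$, and let $N\ge B_0$ be an integer. Suppose that $\sigma$ assigns to the variables words over $S$ of total length at most $N$, and that $\sigma(U)$ and $\sigma(V)$ are $(N/B_0)$-aligned for every equation $U=V$.

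Then $\cW$ has a solution $h$ of size at most $B_0$ over a free monoid, with involution in the group case, and there is a morphism $\alpha$ to $M$ with $d(\sigma,\alpha h)\le\eps N$.
\end{proposition}

The monoid case of Theorem~\ref{thm:main} follows. Choose $C$ so that $B\ge3B_0$. If $|\sigma|<B$, then the defect is less than $1$, so $\sigma$ is itself a pattern of size less than $B$. Otherwise, observe that words at edit distance $D$ are $3D$-aligned, since $D$ edits shift each position by at most $D$. Hence the proposition applies with $N=|\sigma|$.

The rest of this section proves the proposition. Constants in $\Oh$-notation are computable from $\cW$. We use a parameter $\eta$, which will be $\eps$ divided by a sufficiently large constant.

\subsection{Bands and contents}
We may assume that every variable occurs in $\cW$. Let $W$ be the concatenation of all sides of all equations. Append one new variable, whose value consists of blanks, so that the value of the whole word has length $|W|N$. In the group case, append the formal inverse of the resulting word as well. We obtain a word in the variables, say of length $n$, whose value $w$ has length between $N$ and $\Oh(N)$.

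Place the letters of $w$ at the midpoints of $|w|$ equal parts of $[0,1]$, and \emph{divide all distances in $M$ by $|w|$}. The \emph{content} $c(I)$ of an interval $I$ is the product of the letters lying in $I$. We extend $w$ periodically to the real line.

The occurrences of variables divide $[0,1]$ into \emph{elementary intervals}, with \emph{base points} $0=b_0\le\dots\le b_n=1$. A \emph{band} is an ordered pair of intervals, called its \emph{bases}. We take a band, in each direction, for any two occurrences of the same symbol and for the two sides of each equation.

In the group case we put $\iota(x)=1-x$, and we include the mirror images under $\iota$ of all bands. Then $c(\iota I)=c(I)^{-1}$. In the monoid case everything said about $\iota$ is to be ignored.

Subsection~\ref{ss:exp} defines a constant $K_0\ge1$ which depends only on $n$. Put $K=K_0/\eta$, let $m$ be the least odd integer with $m\ge2K\eta^{-9}$, and set
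\[
\rho_0=m^{-\lceil9\eta^{-18}\rceil-1},\qquad P=\rho_0^{-2},\qquad E=\eta^4\rho_0 .
\]
Since $\log P=\Oh(\eta^{-19})$, we can choose $C_0$ so that $B_0\ge P^{n+1}$. Both the alignment error and the weight $1/|w|$ of a letter are then at most $P^{-n-1}$. In particular,
\begin{equation}\label{eq:len}
d(c(I),1)\le|I|+E .
\end{equation}

By Dirichlet's approximation theorem there is a positive integer $Q\le P^n$ such that every $b_i$ is within $1/(PQ)$ of a multiple of $1/Q$. Move each base point to that multiple, leaving the letters where they are. This preserves the weak order of the base points and their symmetry under $\iota$. The content of an elementary interval changes by at most $E$.

The lengths of the two bases of a band are now multiples of $1/Q$ which differ by at most $5/(PQ)$, so they are equal. We can therefore regard each band as a translation from its first base to its second. A \emph{move} applies a band to an interval contained in its first base.

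\begin{lemma}\label{lem:move}
If a sequence of moves carries $I$ to $I'$, then $d(c(I),c(I'))\le E$.
\end{lemma}
\begin{proof}
By alignment, and because the base points were displaced by at most $1/(PQ)$, one move changes the content by $\Oh(1/(PQ))$. All translations are multiples of $1/Q$, so a shortest sequence from $I$ to $I'$ has at most $Q$ moves. The total change is $\Oh(1/P)$, which is at most $E$ when $\eta$ is small.
\end{proof}

\subsection{The choice of a scale}
For $\rho\ge\rho_0$ define the \emph{window} $w_\rho(x)=c([x-\rho,x+\rho))$, and put
\[
f_\rho(x,y)=\frac{d(w_\rho(x),w_\rho(y))}{2\rho}.
\]
This is a step function on $(\mathbb R/\mathbb Z)^2$ with values in $[0,3]$. By \eqref{eq:metric} and \eqref{eq:len},
\begin{equation}\label{eq:lip}
|f_\rho(x+s,y)-f_\rho(x,y)|\le f_\rho(x+s,x)\le(|s|+E)/\rho .
\end{equation}
The next lemma finds a scale at which much larger shifts have little effect on average.

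\begin{lemma}\label{lem:scale}
There is $\rho$ with $\rho_0\le\rho\le m^{-2}$ such that
\[
\int_0^1\!\!\int_0^1\sup_{|s|\le K\rho}|f_\rho(x+s,y)-f_\rho(x,y)|\,dx\,dy=\Oh(\eta^4).
\]
\end{lemma}
\begin{proof}
For $|i|\le(m-1)/2$ let $T_if_\rho(x,y)=f_\rho(x+2i\rho,y+2i\rho)$, and let $A$ be the average of these $m$ functions. A window of radius $m\rho$ is a product of $m$ windows of radius $\rho$, so \eqref{eq:metric} gives $0\le f_{m\rho}\le A$. In $L^2$ of the torus it follows that
\[
\frac1m\sum_i\|T_if_\rho-f_{m\rho}\|_2^2
=\|f_\rho\|_2^2-2\langle A,f_{m\rho}\rangle+\|f_{m\rho}\|_2^2
\le\|f_\rho\|_2^2-\|f_{m\rho}\|_2^2 .
\]
As $\rho$ runs through $m^{-2},m^{-3},\dots,\rho_0$, the right sides sum to at most $9$. Choose $\rho$ for which the right side is at most $\eta^{18}$. Then $f_\rho$ is within $\eta^9$ of a translate of $f_{m\rho}$ in $L^2$, and hence in $L^1$.

By \eqref{eq:lip}, shifting the first argument of $f_{m\rho}$ by at most $K\rho$ changes its value by at most $2K/m\le\eta^9$. Therefore
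\[
\iint|f_\rho(x+s,y)-f_\rho(x,y)|\,dx\,dy\le3\eta^9\qquad(|s|\le K\rho).
\]
Sum this over the $\Oh(\eta^{-5})$ multiples of $\eta^4\rho$ in $[-K\rho,K\rho]$. By \eqref{eq:lip} the remaining values of $s$ add at most $2\eta^4$.
\end{proof}

Fix this $\rho$, and write $f=f_\rho$. Note that $E\le\eta^4\rho$ and $K\rho\le\eta$.

\subsection{Cells}
The \emph{core} of a base $[a,b]$ is the interval $[a+\rho,b-\rho]$, which may be empty. Write $x\sim x'$ for the equivalence relation generated by the bands restricted to their cores. Its classes are finite. By Lemma~\ref{lem:move},
\begin{equation}\label{eq:class}
x\sim x'\quad\Longrightarrow\quad f(x,x')\le\eta^4/2 .
\end{equation}

Let $\Sigma$ be the set of points $b_i$ and $b_i\pm\rho$ which lie in $[0,1]$. Remove from $[0,1]$ all points equivalent to a point of $\Sigma$, and call the remaining open intervals \emph{cells}. A cell which meets a core lies in that core, and the band maps it onto a cell. Cells connected by such maps form a \emph{family}.

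There are at most $|\Sigma|$ families. Indeed, join the left endpoint of a cell to $\Sigma$ by a shortest chain of restricted bands. Until it reaches $\Sigma$, the point is interior to each core used, so the cell travels with it.

Call a cell \emph{wide} if its length exceeds $\rho$, and \emph{narrow} otherwise. A wide cell is at distance at least $\rho$ from every base point. Thus \emph{a wide cell which meets a base lies in its core}.

\subsection{Labels and zones}
Let $T=\lceil\eta^{-2}\rceil$. A \emph{label} is one of the symbols $z_1,\dots,z_T$ and $\infty$, or, in the group case, one of $\ov z_1,\dots,\ov z_T$ and $0$. We put $\ov0=0$ and $\ov\infty=\infty$.

\begin{lemma}\label{lem:label}
There are windows $u_1,\dots,u_T$ of radius $\rho$ and a step function $\lambda$ from $[0,1]$ to the labels with the following properties.
\begin{enumerate}
\item If $x\sim x'$, then $\lambda(x)=\lambda(x')$. Moreover $\lambda(\iota x)=\ov{\lambda(x)}$.
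\item The window $w_\rho(x)$ is within $\Oh(\eta\rho)$ of $u_t$ if $\lambda(x)=z_t$, and of $u_t^{-1}$ if $\lambda(x)=\ov z_t$.
\item Outside a set of measure $\Oh(\eta)$, the points of narrow cells have a label other than $\infty$.
\item There is a set $R\subseteq[0,1]$ of measure $\Oh(\eta)$ such that, for $x\notin R$, the label is constant on $[x-K\rho,x+K\rho]\cap[0,1]$. If this constant is $0$, then for a single index $t$ all windows of radius $\rho$ centred in that interval are within $\Oh(\eta\rho)$ of both $u_t$ and $u_t^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $y_1,\dots,y_T\in[0,1]$ and $r\in[2\eta,3\eta]$ uniformly and independently. Put $u_t=w_\rho(y_t)$ and
\[
F_t(x)=\min_{x'\sim x}f(x',y_t).
\]
This is a step function. It is constant on classes and, by \eqref{eq:class}, within $\eta^4$ of $f(x,y_t)$.

Given $x$, take the least $t$ for which one of the inequalities $F_t(x)\le r$ and $F_t(\iota x)\le r$ holds. Let $\lambda(x)$ be $z_t$ if only the first holds, $\ov z_t$ if only the second holds, and $0$ if both hold. If there is no such $t$, let $\lambda(x)=\infty$. Then (1) and (2) hold.

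For (3), cut each narrow cell into $\lceil1/\eta\rceil$ equal parts, and unite corresponding parts within each family. This partitions the union of the narrow cells into $\Oh(1/\eta)$ sets $A_j$. By \eqref{eq:lip} and \eqref{eq:class}, we have $f(x,y)\le2\eta$ for $x,y\in A_j$. So no point of $A_j$ has label $\infty$ if $A_j$ contains some $y_t$. The expected measure of the exceptional set in (3) is at most
\[
\sum_j|A_j|(1-|A_j|)^T\le\sum_j\frac1T=\Oh(\eta).
\]

For (4), let $R$ be the set of $x$ for which the truth value of one of the at most $2T$ inequalities varies on $[x-K\rho,x+K\rho]\cap[0,1]$. For a given inequality this requires $r$ to lie between the infimum and the supremum of its left side on that interval. By Lemma~\ref{lem:scale} and the symmetry $\iota$, the difference between these two numbers has mean $\Oh(\eta^4)$ over $x$ and $y_t$. Hence the expected measure of $R$ is $\Oh(T\eta^4/\eta)=\Oh(\eta)$. For $x\notin R$ the least index $t$ is constant on the interval, which gives the assertion about the label $0$.

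Some choice makes the sum of the two measures $\Oh(\eta)$.
\end{proof}

A \emph{zone} is a maximal subinterval of $(0,1)$ on which $\lambda$ is constant. A \emph{piece} is a nonempty intersection of a zone with an open elementary interval. Call a piece \emph{long} if its length exceeds $K\rho$. A point outside $R$ and at distance more than $K\rho$ from all base points lies in a long piece. Therefore
\begin{equation}\label{eq:short}
\text{the pieces which are not long have total length }\Oh(\eta).
\end{equation}

\subsection{The exponents}\label{ss:exp}
Let $G\ge n$ be a constant, to be fixed below, and put $K_0=(4G)^{2n+1}$. Call a piece \emph{marginal} if its distance to some base point is at most $\rho$. A piece which is not marginal is a whole zone. At most $2n$ marginal pieces are longer than $\rho$. Hence one of the numbers $L=(4G)^i\rho$, with $1\le i\le2n+1$, satisfies
\begin{equation}\label{eq:gap}
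\text{no marginal piece has its length in }[L/G,\,2L].
\end{equation}
Note that $4G\rho\le L\le K_0\rho=\eta K\rho$. Call a piece \emph{active} if its length is at least $L$ and its label is neither $0$ nor $\infty$.

\begin{lemma}\label{lem:partner}
Let $g\colon J\to J'$ be a band, and let $Z$ be a zone with an active piece in $J$. There is a unique zone $Z'$ such that $g$ maps the part of $Z$ in the core of $J$ onto the part of $Z'$ in the core of $J'$. This zone has the same label as $Z$, and it has an active piece in $J'$.
\end{lemma}
\begin{proof}
The part of $Z$ in the core has length at least $L$. Indeed, an active piece in $J$ either lies in the core or is marginal, and in the second case it is longer than $2L$. Since $g$ preserves labels on the core, $Z'$ exists, is unique and has the same label.

If $Z'$ is a single piece which is not marginal, then it is active. Otherwise all its pieces are marginal. One of those in $J'$ has length at least $L/n\ge L/G$, and it is active by \eqref{eq:gap}.
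\end{proof}

We look for an integer $k(I)$ for each active piece $I$ such that $k(\iota I)=k(I)$ and, in each situation of Lemma~\ref{lem:partner},
\begin{equation}\label{eq:bal}
\sum_{I\subseteq Z\cap J}k(I)=\sum_{I'\subseteq Z'\cap J'}k(I').
\end{equation}
Both sums run over active pieces.

\begin{lemma}\label{lem:exp}
For a suitable $G$ depending only on $n$, these equations have an integer solution with
\[
\bigl|2\rho\,k(I)-|I|\bigr|\le L
\]
for every active piece $I$. In particular $0\le k(I)\le|I|/\rho$.
\end{lemma}
\begin{proof}
Consider the real vector $v(I)=|I|/(2\rho)$. If neither zone in \eqref{eq:bal} has a marginal piece, then the equation reads $k(I)=k(I')$, and $|I|=|I'|$. The equations $k(\iota I)=k(I)$ have the same form. Identify the unknowns linked by equations of these two kinds. The vector $v$ respects the identifications.

Each remaining equation is determined by a band and one of the at most $2n$ active marginal pieces, and it has at most $2n$ terms. Ignoring unknowns which do not occur, we obtain a matrix from a finite list that depends only on $n$. Let $H$ be a constant for Lemma~\ref{lem:lin} which is valid for the whole list.

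By \eqref{eq:gap}, the total length of the active pieces on one side of \eqref{eq:bal} is within $nL/G+2\rho$ of the length of the part of that zone in the core. So $v$ satisfies each equation up to an error $t=(n+2)L/(G\rho)$. Lemma~\ref{lem:lin} gives an integer solution within
\[
H(t+1)\le H(n+3)L/(G\rho)
\]
of $v$; the unknowns which do not occur are simply rounded. Take $G=2H(n+3)$.
\end{proof}

\subsection{The exact solution}
A \emph{slab} is an intersection, of length at least $\rho$, of a wide cell with a zone labelled $\infty$. A slab which meets a base lies in its core, and the band maps it onto a slab. The reflection $\iota$ also permutes the slabs. Divide the slabs into classes under moves.

To a class invariant under $\iota$ assign the empty word. To every other class assign a new letter, with mirror classes receiving mutually inverse letters. Let $\alpha$ send such a letter to the content of one slab of its class, choosing mirror slabs for mirror classes. Put $\alpha(z_t)=u_t$ and $\alpha(\ov z_t)=u_t^{-1}$.

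For an interval $J$ between two base points we define a word $h(J)$ by reading $J$ from left to right. A slab contributes the word assigned to its class. An active piece $I$ with label $z$ contributes $z^{k(I)}$. Nothing else contributes.

\begin{lemma}
For every band $J\to J'$ we have $h(J)=h(J')$. Moreover $h(\iota J)=\ov{h(J)}$.
\end{lemma}
\begin{proof}
The active pieces of one zone in $J$ contribute a single power of its label. Lemma~\ref{lem:partner}, applied to the band and to its inverse, gives a bijection between the contributing zones for $J$ and for $J'$. It preserves labels, and it preserves exponents by \eqref{eq:bal}. The band also matches the slabs and preserves their classes. All these zones and slabs meet the core in disjoint intervals, so their order is preserved. The last assertion holds because the construction is symmetric under $\iota$.
\end{proof}

Define $h(X)$ to be the word of any occurrence of $X$. By the lemma, $h$ is well defined and solves $\cW$. Its size is at most $2/\rho\le B_0$.

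\begin{lemma}
The sum of $d(c(J),\alpha h(J))$ over the elementary intervals $J$ is $\Oh(\eta)$.
\end{lemma}
\begin{proof}
Split the elementary intervals into active pieces, long pieces with label $0$, slabs, and the gaps between them. There are $\Oh(1/\rho)$ parts, so an error $\Oh(E)$ in each part contributes $\Oh(\eta)$ in total. By \eqref{eq:metric} it suffices to estimate the parts separately.

\emph{Active pieces.} Let $I$ have label $z_t$; the label $\ov z_t$ is symmetric. Tile $I$ by intervals of length $2\rho$, leaving a remainder shorter than $2\rho$. Lemmas~\ref{lem:label}(2) and~\ref{lem:exp} give
\[
d\bigl(c(I),u_t^{k(I)}\bigr)=\Oh(\eta|I|+L).
\]
This is $\Oh(\eta|I|)$ if $I$ is long, and $\Oh(|I|)$ in any case. By \eqref{eq:short} the total is $\Oh(\eta)$.

\emph{Long pieces with label $0$.} Tile such a piece $I$ by intervals of length $4\rho$, leaving $\Oh(\rho)$ at its ends. If a tile is not contained in $R$, then Lemma~\ref{lem:label}(4) shows that its content is within $\Oh(\eta\rho)$ of $u_tu_t^{-1}=1$. Hence $d(c(I),1)=\Oh(\eta|I|+|I\cap R|)$, and the total is $\Oh(\eta)$.

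\emph{Slabs.} If a slab contributes a letter, then the error is at most $E$ by Lemma~\ref{lem:move}. Otherwise a sequence of moves translates the slab $I$ onto $\iota I$. Let $I_1$ and $I_2$ be the left and right halves of $I$. The translation carries $I_1$ onto $\iota I_2$, up to endpoints. So $c(I_1)$ is within $\Oh(E)$ of $c(I_2)^{-1}$, and $d(c(I),1)=\Oh(E)$.

\emph{Gaps.} Apart from finitely many points, a point in a gap is of one of three kinds. It may lie in a piece which is not long; these points have measure $\Oh(\eta)$ by \eqref{eq:short}. It may have label $\infty$ and lie in a narrow cell; these have measure $\Oh(\eta)$ by Lemma~\ref{lem:label}(3). Or it may lie in an intersection, shorter than $\rho$, of a wide cell with a long piece labelled $\infty$. Each long piece has at most two such intersections, so these points have measure at most $2/K$. Now apply \eqref{eq:len}.
\end{proof}

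Undoing the normalization, we obtain $d(\sigma,\alpha h)=\Oh(\eta N)$. This proves Proposition~\ref{prop:core}.

\section{Proof of Theorem~\ref{thm:main} in the group case}\label{sec:grp}

We reduce to Proposition~\ref{prop:core}. Two things have to be shown. First, a triangle which closes up to an element of small norm still has a centre, although that element may be long. Second, after a small change of the assignment, words at small distance are aligned. Constants in this section may also depend on $\kappa$.

\subsection{Centres of approximate triangles}
We use three standard facts about a hyperbolic Cayley graph; see \cite[Chapter III.H]{BH}. Geodesic triangles are within $\Oh(1)$ of tripods. The Gromov product $(u|v)$ at $1$ is within $\Oh(1)$ of the distance from $1$ to a geodesic joining $u$ and $v$. Finally, iterating the four-point inequality gives
\[
(v_0|v_k)\ge\min_i\,(v_i|v_{i+1})-\Oh(\log 2k).
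\]

\begin{lemma}\label{lem:tri}
Regard a closed path made of $k$ geodesics as a polygon with one corner for each of its vertices. This polygon has a triangulation by chords whose ends are at distance $\Oh(\log2k)$ in the Cayley graph.
\end{lemma}
\begin{proof}
Call the distance from $1$ the height. Remove the vertices in order of decreasing height, each time joining the two current neighbours by a chord, until at most three vertices remain. Let $uv$ be a chord. The removed vertices between $u$ and $v$ are at least as high as both. So the heights of $u$ and $v$ differ by at most $1$, and the path between them never drops below the smaller of the two. That path consists of at most $k+1$ geodesics. Hence $(u|v)\ge|u|-\Oh(\log2k)$, which gives the claim.
\end{proof}

\begin{lemma}\label{lem:centre}
Let $x,y,z$ be geodesic words of length at most $N$, where $N\ge1$, and let $D=\|xyz\|$. There are factorizations $x=x_1x_2$, $y=y_1y_2$ and $z=z_1z_2$ with
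\[
\|x_2y_1\|,\ \|y_2z_1\|,\ \|z_2x_1\|\ \le\ D+\Oh(N^{2/3}).
\]
\end{lemma}
\begin{proof}
We may assume that the word $xyz$ is nonempty. We have $D\le3N$. Choose a positive integer $e=\Oh(\log2N)$ which bounds the chords in Lemma~\ref{lem:tri} whenever $k\le100Ne$.

A \emph{diagram} is a finite connected graph in a closed disc, containing the boundary circle, whose edges are labelled by letters or blanks. The circle reads $xyz$. At most $D$ faces are designated as \emph{holes}, and the norms of their labels sum to at most $D$. Each hole is bounded by a simple cycle of at most $2e$ edges, which meets the rest of the graph in one vertex. The label of every other face represents $1$. Edges which lie neither on the circle nor on a hole are called \emph{stem edges}.

An expression of $xyz$ as a product of $D$ conjugates of letters gives a diagram. By the usual van Kampen argument, the norm of the label of a simple cycle is at most the sum of the norms of the faces inside it. Fix a diagram with the fewest stem edges.

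\emph{Step 1: the diagram has $\Oh(Ne)$ vertices.}
No stem edge lies on a cycle, since deleting it would merge two faces with trivial labels. No vertex has degree one. So the stem edges form trees attached to the circle, and exactly one face is not a hole. The branch vertices and the vertices where holes are attached cut these trees into at most $2D$ arcs. By minimality each arc has a geodesic label.

The boundary of the face which is not a hole consists of $\Oh(N)$ \emph{sides}: two for each arc, one for each hole, and at most $D+3$ geodesic segments of the circle. Triangulate it by Lemma~\ref{lem:tri}. Any chord can be added to the diagram as a path of at most $e$ edges, splitting the face into two faces with trivial labels. Let $s$ be a side of an arc, and consider the chords joining $s$ to another side $s'$.
\begin{itemize}
\item Suppose that $s'$ bounds a hole. Since $s$ is geodesic, the ends of these chords on $s$ lie in a segment of length at most $4e$.
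\item Suppose that $s'$ lies on the circle or on another arc. If two of the chords had ends more than $2e$ apart on $s$, we could add both and delete the segment between these ends, which now lies on a cycle. This would reduce the number of stem edges.
\item Suppose that $s'$ is the other side of the same arc, and let a chord join the vertices $p,p'$ of the arc. They are at most $e$ apart along the arc, since otherwise we could replace the segment between them by the chord. Suppose both are interior to the arc. The chord and the segment form a simple cycle of at most $2e$ edges which encloses the part of the tree beyond it, and hence at least one hole. Erasing the inside and declaring it a hole would reduce the number of stem edges. So these chords end within $e$ of the ends of $s$.
\end{itemize}

Every edge of $s$ is within $e$ of an end of $s$ or of a chord from $s$ to another side. To see this, take the outermost chord with both ends on $s$ which spans the edge, or the edge itself if there is none. It spans at most $e$ edges because $s$ is geodesic, and the triangle beyond it has its third vertex off $s$.

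Consequently the length of $s$ is $\Oh(e(1+j))$, where $j$ is the number of sides joined to $s$ by chords. Chords do not cross, so only $\Oh(N)$ pairs of sides are joined. The number $\Lambda$ of vertices of the diagram is therefore $\Oh(Ne)$.

\emph{Step 2: three boundary vertices close to each other.}
Add all chords, now as single edges labelled by group elements of length at most $e$. Subdivide each hole by a fan of edges, labelled by the initial segments of its boundary. Every face now has at most three edges, every label has length at most $2e$, and the norms of the faces still sum to at most $D$.

The \emph{level} of a vertex is its combinatorial distance from the boundary segment $x$. We claim that there are vertices on $x$, $y$ and $z$ at mutual combinatorial distance $\Oh(\sqrt\Lambda)$. This is clear if the corner between $y$ and $z$ has level at most $\lceil\sqrt\Lambda\rceil$. Otherwise choose a level $t$, with $1\le t\le\lceil\sqrt\Lambda\rceil$, which contains at most $\sqrt\Lambda$ vertices.

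Call an edge \emph{crossing} if it joins levels $t-1$ and $t$. The boundary of each face traverses zero or two crossing edges. The segment $x$ has none, while $y$ and $z$ have an odd number each. So a chain of faces, linked by crossing edges, leads from $y$ to $z$. The ends in level $t$ of successive crossing edges are equal or adjacent. Thus level $t$ contains a path from $y$ to $z$, and the claim follows.

Cut $x$, $y$ and $z$ at the three vertices. Any two of them are joined by a simple path whose label has length $\Oh(e\sqrt\Lambda)=\Oh(N^{2/3})$. Close up this path by a copy of the corresponding boundary segment, drawn outside the disc. The resulting simple cycle has norm at most $D$, which gives the three bounds.
\end{proof}

\subsection{Efficient words}
\begin{definition}
Let $0<\beta<1$. A geodesic word is \emph{$\beta$-efficient} if every factor $v$ of it satisfies
\[
|v|\le|g|+d(v,g)/\beta\qquad\text{for all }g\in M.
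\]
\end{definition}
Factors and inverses of efficient words are efficient. Taking $g=1$ shows that $|v|\le\|v\|/\beta$.

\begin{lemma}\label{lem:align}
Let $p,q$ be $\beta$-efficient words of length at most $N$, with $d(p,q)\le D$. Then $p$ and $q$ are $\Oh((D+N^{2/3})/\beta)$-aligned.
\end{lemma}
\begin{proof}
By efficiency their lengths differ by at most $D/\beta$. Let $i\le\min(|p|,|q|)$. Apply Lemma~\ref{lem:centre} to $x=p[0,i]$, $y=p[i,|p|]$ and $z=\ov q$, and write $D'=D+\Oh(N^{2/3})$ for its bound.

The word $x_2y_1$ is a factor of $p$ of norm at most $D'$, so $|x_2|\le D'/\beta$. The words $x_1$ and $\ov{z_2}$ are prefixes of $p$ and $q$ at distance at most $D'$, so their lengths differ by at most $D'/\beta$. It follows that $d(p[0,i],q[0,i])\le4D'/\beta$. A factor is a quotient of two prefixes, so corresponding factors are within $8D'/\beta$.
\end{proof}

Making an assignment efficient increases its defect, and Lemma~\ref{lem:align} then divides the defect by $\beta$. We therefore need the change to be much smaller than $\beta N$.

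\begin{lemma}\label{lem:eff}
Let $|\sigma|\le N$ and $0<\gamma<1$. There are a number $\beta$ with $\gamma^{\lceil1/\gamma\rceil}\le\beta\le\gamma$ and an assignment $\sigma'$ with
\[
|\sigma'|\le N,\qquad d(\sigma,\sigma')\le2\gamma\beta N,
\]
such that all geodesic words for the values of $\sigma'$ are $\beta$-efficient.
\end{lemma}
\begin{proof}
For $i\ge1$ let $\sigma_i$ minimize $d(\sigma,\tau)+\gamma^i|\tau|$ over all assignments $\tau$. The minimum exists because distances and sizes are nonnegative integers. Comparison with $\tau=\sigma$ gives $|\sigma_i|\le N$ and $d(\sigma,\sigma_i)\le\gamma^iN$.

Replace a factor $v$ of a geodesic word for $\sigma_i(X)$ by an element $g$. The minimized quantity increases by at most $d(v,g)+\gamma^i(|g|-|v|)$, so this number is nonnegative. Hence the word is $\gamma^i$-efficient.

For some $i\le\lceil1/\gamma\rceil$ we have $|\sigma_{i+1}|-|\sigma_i|\le\gamma N$. Comparison with $\tau=\sigma_{i+1}$ gives
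\[
d(\sigma,\sigma_i)\le d(\sigma,\sigma_{i+1})+\gamma^i\bigl(|\sigma_{i+1}|-|\sigma_i|\bigr)\le2\gamma^{i+1}N .
\]
Take $\beta=\gamma^i$ and $\sigma'=\sigma_i$.
\end{proof}

\subsection{The reduction to word equations}
Write the equations of $\cS$ as relators. Introduce a variable $O$ with the relator $OOO^{-1}$, and a variable for each proper nonempty prefix of each relator. A relator $X_1\cdots X_l$ is then replaced by the relators $P_{i-1}X_iP_i^{-1}$, where $P_0=P_l=O$. Extend $\sigma$ by $\sigma(O)=1$ and by the values of the prefixes. This preserves the defect and multiplies the size by at most a constant. Solutions of the new system restrict to solutions of $\cS$.

All relators now have the form $XYZ$, where $X,Y,Z$ are variables or their inverses. For each relator take six new variables and the word equations
\[
X=X_1X_2,\quad Y=Y_1Y_2,\quad Z=Z_1Z_2,\quad
\ov{X_2}=Y_1,\quad\ov{Y_2}=Z_1,\quad\ov{Z_2}=X_1 .
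\]
Call the resulting system $\cW$. As in \cite{CDE}, a solution of $\cW$ over a free monoid with involution satisfies $XYZ=1$ in the corresponding free group. It therefore yields a pattern for $\cS$.

Fix an integer $a$, depending only on $\cS$, such that $N=a|\sigma|$ bounds the total length of the words assigned below to the variables of $\cW$. Let $B_0$ be given by Proposition~\ref{prop:core} for $\cW$ and the accuracy $\eps/(2a)$. We distinguish two cases.

\emph{Case 1: $|\sigma|<1/\delta$.} The defect is less than $1$, so $\sigma$ is a solution. If $|\sigma|<B$, take $\tau=\sigma$; in a free group this is itself a pattern. If $|\sigma|\ge B$, choose geodesic words for the values, and cut each triangle at vertices nearest to the centre of its tripod. The two sides of each equation of $\cW$ are then $\Oh(1)$-aligned. For large $C$, Proposition~\ref{prop:core} applies and gives the required instance.

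\emph{Case 2: $|\sigma|\ge1/\delta$.} Apply Lemma~\ref{lem:eff} to the extended assignment, with its own size as the bound and with $\gamma=1/(a'B_0)$, where $a'$ is a large constant. We obtain $\beta$ and $\sigma'$ with $d(\sigma,\sigma')\le2\gamma\beta N$.

We have $\log(1/(\gamma\beta))=\Oh(B_0^2)$ and $\delta=\exp(-B)$. So a large $C$ ensures $\delta\le(\gamma\beta)^3$. Both $\delta N$ and $N^{2/3}$ are then at most $\gamma\beta N$, and in particular $\df(\sigma')=\Oh(\gamma\beta N)$.

Choose geodesic words for $\sigma'$, and factorize each triangle by Lemma~\ref{lem:centre}. The first three equations for that triangle hold exactly. The two sides of each of the other three are $\beta$-efficient words at distance $\Oh(\gamma\beta N)$. By Lemma~\ref{lem:align} they are $\Oh(\gamma N)$-aligned, with a constant independent of $a'$. For large $a'$ they are therefore $(N/B_0)$-aligned.

Proposition~\ref{prop:core} now gives a pattern $h$ of size at most $B_0\le B$ and an instance $\tau=\alpha h$ with
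\[
d(\sigma,\tau)\le2\gamma\beta N+\frac{\eps}{2a}N\le\eps|\sigma| .
\]
Theorem~\ref{thm:main} is proved.

\section{Examples}\label{sec:ex}

Let $F_0=a$, $F_1=ab$ and $F_{i+1}=F_iF_{i-1}$ be the Fibonacci words. The words $F_{i+1}F_i$ and $F_iF_{i+1}$ differ only in the order of their last two letters. Thus
\[
\sigma_i(X)=F_{i+1},\qquad\sigma_i(Y)=F_i
\]
has defect at most $2$ for $XY=YX$, although its two values form a basis of the free group on $a,b$. By Theorem~\ref{thm:main}, $o(|\sigma_i|)$ edits turn the two values into powers of one word.

The same example shows that $d$ cannot be replaced by the ordinary word metric $|g^{-1}h|$. The defect of $\sigma_i$ in that metric is $4$. Suppose that $\sigma_i$ were within $\eps|\sigma_i|$ of a commuting pair, written in reduced form as $tu^pt^{-1}$ and $tu^qt^{-1}$. The Fibonacci words are positive, so $|t|=\Oh(\eps|\sigma_i|)$. They contain no fourth powers \cite{Ka}, so $p$ and $q$ are bounded when $\eps$ is small. Then $|F_{i+1}|/|F_i|$ is within $\Oh(\eps)$ of one of finitely many rational numbers. This is impossible for small $\eps$ and large $i$, since the ratio tends to the golden mean.

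Constants cannot be kept fixed. Every word has defect at most $2$ for the equation $aX=Xa$, whereas the exact solutions are the powers of $a$. Theorem~\ref{thm:main} applies once $a$ is treated as a variable, and for a long word $X$ it is enough to erase $a$.

Finally, the error $\eps$ cannot be removed from the finite parametrization. For $XY=YX$ no finite set of patterns produces all the solutions $(a^p,a^q)$. For $XYZ=ZTX$ no finite parametrization exists even if integer exponents are allowed \cite{Hm}.

\end{document}
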